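# Analytic Haefliger structures from solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$ and all large $q$, a real vector bundle of rank $q$ over a complex of dimension at most $(2-\varepsilon)q$ is the normal bundle of a real analytic, volume preserving Haefliger structure, provided that its rational Euler class vanishes. This proviso is automatic for odd $q$. By Bott's vanishing theorem, the constant $2$ is optimal. We deduce an existence theorem for transversely analytic foliations with invariant volume on open manifolds.

**Contents.** 1 Introduction · 2 Solvable groups of analytic diffeomorphisms · 3 Reduction to a rational lifting problem · 4 Construction of lifts

## 1 Introduction

In [H1, H2], Haefliger reduced the existence of foliations on open manifolds to a lifting problem. A plane field is homotopic to a foliation with a given type of transverse structure if and only if the classifying map of its normal bundle lifts to the classifying space of the corresponding groupoid of germs. Thurston [T2] extended this reduction to smooth foliations of codimension $q\ge2$ on closed manifolds. It remains to decide which bundles lift. The basic obstruction is due to Bott [Bt]: the rational Pontryagin ring of such a bundle vanishes above degree $2q$.

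Positive results have come from the connectivity of the homotopy fibre of the classifying space over $BO_q$. This fibre is contractible in class $C^1$ [Ts] and $(q+1)$-connected in class $C^\infty$ [T1]. The Haefliger–Thurston conjecture predicts that it is $2q$-connected in class $C^\infty$, so that every bundle over a complex of dimension at most $2q+1$ would lift; see [Me], [N] and [NY, Question 9.1]. For real analytic and for volume preserving structures, the general results that we know of reach only dimension $q+O(1)$ [H2, Mc]. In the volume preserving case connectivity cannot give more, because the transverse volume class is non-zero on $\pi_q$ of the fibre.

This paper shows that Bott's bound is asymptotically the true one, even if both conditions are imposed. Throughout, $\Gamma_q$ is the groupoid of germs of *real analytic local diffeomorphisms of $\mathbb R^q$ with Jacobian determinant $\pm1$*, and $B\Gamma_q\to BO_q$ classifies the normal bundle. Euler classes are twisted by the orientation character.

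**Theorem 1.1.** *For every $\varepsilon>0$ there is a $q_0$ with the following property. Let $q\ge q_0$, let $X$ be a CW complex of dimension at most $(2-\varepsilon)q$, and let $\nu$ be a real vector bundle of rank $q$ over $X$. If $q$ is even, suppose that the rational Euler class of $\nu$ vanishes. Then the classifying map of $\nu$ lifts to $B\Gamma_q$.*

The constant $2$ cannot be increased. Indeed, for $j=\lfloor q/2\rfloor+1$ the bundle $\mathcal O(1)\oplus\mathbb R^{q-2}$ over $\mathbb{CP}^{2j}$ violates Bott's condition, and $4j\le 2q+4$.

**Corollary 1.2.** *For every $\varepsilon>0$ and all large $n$, the following holds. Let $\xi$ be a plane field of codimension $q\ge(\frac12+\varepsilon)n$ on an open $n$-manifold, and suppose that $q$ is odd or that the normal bundle of $\xi$ has vanishing rational Euler class. Then $\xi$ is homotopic to a foliation whose transverse coordinate changes are real analytic and volume preserving.*

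The geometric input is a family of solvable groups of diffeomorphisms of $\mathbb R^q$, constructed in Section 2. It gives the following result in every codimension.

**Theorem 1.3.** *The homomorphism $\mathbb Q[p_1,p_2,\dots]\to H^*(B\Gamma_q;\mathbb Q)$ is injective in degrees at most $2q-4$.*

There are two steps from Theorem 1.3 to Theorem 1.1. In Section 3 we dispose of all questions of torsion and divisibility, using flat structures on the normalizer of a maximal torus, in the spirit of Milnor [Mi]. In Section 4 we pass from homology classes to lifts. Products of Haefliger structures turn the chains on the spaces $B\Gamma_q$ into a commutative algebra, and we attach cells to such algebras as in [GKR]. A Noetherian argument shows that the superfluous homology of our model dies after a bounded number of stabilizations. A form of the ghost lemma [Ch] then shows that $O(\sqrt q)$ stabilizations remove all obstructions.

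We do not reach the exact bound $2q+1$, we do not estimate $q_0$, and we leave open whether the hypothesis on the Euler class is needed.

## 2 Solvable groups of analytic diffeomorphisms

In this section we construct the cycles on which the rest of the paper depends, and we prove Theorem 1.3.

Chains and homology have rational coefficients unless stated otherwise. Fibres, pullbacks and pushouts are meant in the homotopy invariant sense. We call a space *mod $p$ acyclic* if it has the $\mathbb F_p$-homology of a point for every prime $p$. An example is the classifying space of an iterated extension of $\mathbb Q$-vector spaces. We write
$$\mathcal H=H_*(BO)=\mathbb Q[b_1,b_2,\dots],$$
where $b_j$ is the class of $\mathcal O(1)$ over $\mathbb{CP}^{2j}$, of degree $4j$.

### 2.1 Admissible groups

Let $T=SO_2$, and let $D\subset O_2$ be the discrete group generated by complex conjugation and the rotations of finite order. The fibre of $BD\to BO_2$ is $B\mathbb Q$. Let $W_c=O_1\wr\Sigma_c$ be the group of signed permutations.

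Decompose $\mathbb R^q=\mathbb C^a\times\mathbb R^c$ into $a+1$ blocks. Consider a group $H=H_1\times\dots\times H_a\times W_c$ in which each $H_l$ is trivial, $T$ or $O_2$, and put $H^\delta=H\cap(D^a\times W_c)$.

**Definition 2.1.1.** A discrete group $\Pi$ of analytic diffeomorphisms of $\mathbb R^q$ is *admissible of type $H$* if:

(a) $\Pi$ contains $H^\delta$;

(b) for a fixed ordering of the blocks, all Jacobian matrices of elements of $\Pi$ are block lower triangular, with diagonal part in $H$;

(c) the map $B\Pi\simeq B(\Pi\ltimes\mathbb R^q)\to BH$ given by the diagonal part has mod $p$ acyclic fibre.

By (b), taking germs defines a map $B\Pi\to B\Gamma_q$. Conjugating with positive block scalar matrices deforms the Jacobian cocycle to its diagonal part, without changing it on $H^\delta$. Thus the normal bundle is classified by $B\Pi\to BH\to BO_q$.

**Remark 2.1.2.** Suppose that the diagonal part takes values in $T^r=\mathbb R^r/\mathbb Z^r$. Let $\widetilde\Pi$ be a central extension of $\Pi$ by $\mathbb Z^r$, over which this cocycle lifts to a continuous cocycle $\widetilde\Pi\ltimes\mathbb R^q\to\mathbb R^r$ that is the inclusion on $\mathbb Z^r$. Then $B\Pi\to BT^r=K(\mathbb Z^r,2)$ classifies the extension, up to sign, and has fibre $B\widetilde\Pi$.

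### 2.2 Heisenberg groups

The rational Heisenberg group $\mathrm{He}_j=(\mathbb Q\oplus\mathbb Q^{2j})\rtimes\mathbb Q^{2j}$ acts on $\mathbb C\times\mathbb R^{2j}$ by the maps
$$(w,y)\longmapsto\bigl(e^{2\pi i(t+\langle u,y\rangle)}w,\;y+v\bigr),\qquad t\in\mathbb Q,\quad u,v\in\mathbb Q^{2j}.$$
The kernel of the action is $\mathbb Z$. Let $\Pi_j$ be generated by $\mathrm{He}_j/\mathbb Z$, by $W_{2j}$, and by the conjugation of $w$. Then $\Pi_0=D$. Acting trivially on two further variables embeds $\Pi_{j-1}$ in $\Pi_j$.

**Lemma 2.2.1.** *The group $\Pi_j$ is admissible of type $O_2\times W_{2j}$. The map $H_*(\Pi_j)\to\mathcal H$ is injective, and its image is spanned by $1,b_1,\dots,b_j$.*

*Proof.* Conditions (a) and (b) are clear. By Remark 2.1.2, the fibre in (c) is $B\mathrm{He}_j$.

The cohomology of $\mathrm{He}_j/\mathbb Z$ is the exterior algebra on the coordinates $u_l,v_l$, and the Euler class of the $w$-plane is $x=\pm\sum_l u_lv_l$. The invariants under sign changes are generated by the products $u_lv_l$. Hence the invariants under $W_{2j}$ have the basis $1,x,\dots,x^{2j}$. Conjugation replaces $x$ by $-x$, so $H^*(\Pi_j)=\mathbb Q[x^2]/(x^{2j+2})$. Since $H_*(B(O_2\times W_{2j}))=H_*(BO_2)$, the claim follows. $\square$

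### 2.3 Iterated twisting

In $\Pi_j$, the $2j$ variables $y$ produce the class $b_j$, while the two variables of the twisted plane produce nothing. We now show that a plane which has already been twisted can still serve to twist another one. We need the following standard comparison; cf. [SW].

**Lemma 2.3.1.** *Let a $\mathbb Q$-vector space $V$ act on a $\mathbb Q$-vector space $U$ by commuting locally nilpotent operators, and let the group $V$ act by their exponentials. Then the group chains $C_*(V;U)$ and the Chevalley–Eilenberg complex $\bigwedge V\otimes U$ are connected by quasi-isomorphisms that are natural in $(V,U)$.*

*Proof.* Let $\widehat{\mathrm{Sym}}$ be the union of the completed symmetric algebras of the finite-dimensional subspaces of $V$. It acts on $U$, and it receives ring maps from $\mathbb Q[V]$ and from $\mathrm{Sym}\,V$. In $\mathbb Q[[t_1,\dots,t_n]]$, both $(t_l)_l$ and $(e^{t_l/m}-1)_l$ are regular sequences generating the maximal ideal. Passing to filtered colimits gives
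$$\mathbb Q\otimes^L_{\mathbb Q[V]}\widehat{\mathrm{Sym}}\simeq\mathbb Q\simeq\mathbb Q\otimes^L_{\mathrm{Sym}\,V}\widehat{\mathrm{Sym}}.$$
So both complexes are naturally equivalent to $\mathbb Q\otimes^L_{\widehat{\mathrm{Sym}}}U$. $\square$

Let $\Pi$ be any group of analytic diffeomorphisms of $\mathbb R^n\times\mathbb C^s$ of the form
$$(y,z)\longmapsto\bigl(\phi(y),\lambda_1(y)z_1,\dots,\lambda_s(y)z_s\bigr),\qquad|\lambda_l|=1.\tag{2.3.1}$$
Let $\mathcal O$ be the ring of real analytic functions on $\mathbb R^n$, and put $S=\mathcal O[\operatorname{Re}z,\operatorname{Im}z]$. Let $V$ be the group of analytic maps $g:\mathbb R^n\to\mathbb C^s$, acting by $(y,z)\mapsto(y,z+g(y))$. The group
$$\Pi^+=(S/\mathbb Z)\rtimes(V\rtimes\Pi)$$
acts on $\mathbb R^n\times\mathbb C^s\times\mathbb C$, where $f\in S$ multiplies the last coordinate $w$ by $e^{2\pi if(y,z)}$. The $w$-plane defines a map $B\Pi^+\to BT$.

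**Proposition 2.3.2.** *The image of $H_*(\Pi^+)\to H_*(\Pi)\otimes H_*(BT)$ contains $H_*(\Pi)\otimes H_{4s}(BT)$.*

*Proof.* The space $B(S/\mathbb Z)$ is the generalized Eilenberg–MacLane space of the complex $\mathbb Z\to S$, placed in degrees $2$ and $1$. By Remark 2.1.2, the map to $BT$ is induced by the projection of this complex to $\mathbb Z[2]$. The rational chains on a connected generalized Eilenberg–MacLane space are naturally equivalent to the symmetric algebra on its rationalized complex. Put $E=(\mathbb Q\to S)$, in degrees $2$ and $1$. Then $C_*(B(S/\mathbb Z))\to C_*(BT)$ is identified, equivariantly for $V\rtimes\Pi$, with $\mathrm{Sym}\,E\to\mathrm{Sym}(\mathbb Q[2])$.

It therefore suffices to find a section of
$$C_*(V;E^{\otimes2s})\longrightarrow\mathbb Q[4s]\tag{2.3.2}$$
in the derived category of $\Pi$-modules. By Lemma 2.3.1 we may replace the source by $\bigwedge V\otimes E^{\otimes 2s}$. Since the proposition concerns the image of a linear map, we may also extend scalars to $\mathbb K=\mathbb Q(i)$. Tensor and exterior powers are now taken over $\mathbb K$.

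The ring $\mathcal O_{\mathbb K}=\mathcal O\otimes_{\mathbb Q}\mathbb K$ consists of the complex valued analytic functions, and
$$V_{\mathbb K}=\bigoplus_v\mathcal O_{\mathbb K}\,\partial_v,$$
where $v$ runs through the $2s$ variables $z_l,\bar z_l$. By (2.3.1), $\Pi$ preserves each summand and each subring $\mathcal O_{\mathbb K}[v]\subset S_{\mathbb K}$. Consider the Chevalley–Eilenberg complex
$$C_v=\textstyle\bigwedge(\mathcal O_{\mathbb K}\partial_v)\otimes\bigl(\mathbb K\to\mathcal O_{\mathbb K}[v]\bigr).$$
Give $v$ weight $1$, $\partial_v$ weight $-1$, and $\mathcal O_{\mathbb K}$ weight $0$. The differential and the action of $\Pi$ preserve weights.

The single operator $\partial_v$ is surjective on $\mathcal O_{\mathbb K}[v]$, with kernel $\mathcal O_{\mathbb K}$. By the Hochschild–Serre spectral sequence for the subalgebra $\mathbb K\partial_v$, the homology of $\bigwedge(\mathcal O_{\mathbb K}\partial_v)\otimes\mathcal O_{\mathbb K}[v]$ lies in strictly negative weights. Hence the weight zero part $C_v^0$ maps to $\mathbb K[2]$ by a $\Pi$-equivariant quasi-isomorphism.

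For $v'\neq v$, the summand $\mathcal O_{\mathbb K}\partial_v$ annihilates $\mathcal O_{\mathbb K}[v']$. So the evident map
$$\textstyle\bigotimes_vC_v^0\longrightarrow\bigwedge V_{\mathbb K}\otimes E_{\mathbb K}^{\otimes2s}$$
is an equivariant chain map. Its composite with (2.3.2) is a quasi-isomorphism, and this gives the section. $\square$

**Corollary 2.3.3.** *Let $j_1,\dots,j_r\ge1$ and $q=2(j_1+\dots+j_r)+2$. There is an admissible group $\Pi$ on $\mathbb R^q$ such that $b_{j_1}\cdots b_{j_r}$ lies in the image of $H_*(\Pi)\to\mathcal H$.*

*Proof.* Apply the construction first to the trivial group, with $n=0$ and $s=j_1$. In step $l\ge2$, apply it to the previous group with $s=j_l$. Here $\mathbb C^s$ consists of the previous $w$-plane and of $j_l-1$ new planes with trivial action, and $\mathbb R^n$ consists of all the other previous coordinates. The action has the form (2.3.1).

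After $r$ steps we have a group $\Pi$ acting on $\mathbb R^q$. It satisfies (a) and (b) for the torus $T^r$ rotating the $r$ successive $w$-planes. Replacing $S/\mathbb Z$ by $S$ in every step gives an extension $\widetilde\Pi$ as in Remark 2.1.2. It is an iterated extension of $\mathbb Q$-vector spaces, so (c) holds.

In each step, the diagonal entries of the earlier planes depend only on $y$ and on the image in the previous group. Their Euler classes are therefore pulled back from that group. By Proposition 2.3.2 and induction, $[\mathbb{CP}^{2j_1}\times\dots\times\mathbb{CP}^{2j_r}]\in H_*(BT^r)$ lies in the image of $H_*(\Pi)$. $\square$

After adding trivial coordinates, it follows that $H_i(B\Gamma_q)\to\mathcal H_i$ is surjective for $i\le2q-4$. This proves Theorem 1.3.

## 3 Reduction to a rational lifting problem

Here we construct spaces $B'_q$ over $B\Gamma_q$ to which all admissible groups lift. We then show that the obstruction to the integral lifting problem comes from a class with rational coefficients that vanishes on $B'_q$.

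### 3.1 Connectivity

We use Haefliger's theorem [H1, H2] in the following form. Given a $\Gamma_q$-structure with normal bundle $\nu$ on an open manifold $M$, and an epimorphism $TM\to\nu$, the pair is homotopic to a $\Gamma_q$-foliation with its natural projection. Let $F_q$ be the fibre of $B\Gamma_q\to BO_q$. The next argument is Haefliger's, adapted to our groupoid.

**Lemma 3.1.1.** *For $q\ge1$, the space $F_q$ is $(q-1)$-connected.*

*Proof.* It is connected because $B\Gamma_q$ is connected and $\Gamma_q$ contains reflections. For $1\le i<q$, a map $S^i\to F_q$ defines a framed $\Gamma_q$-structure on the parallelizable open manifold $M=S^i\times\mathbb R^{q-i}$. By Haefliger's theorem we may assume that it is given by an analytic atlas, an analytic density $\mu$ and a framing of $TM$. By Hirsch's theorem, there is an immersion $f:M\to\mathbb R^q$ whose derivative is homotopic to the framing.

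By analytic approximation [G], we may take $f$ analytic. Approximating the last coordinate function, we also find a cooriented analytic hypersurface $Y$ containing a sphere isotopic to $S^i\times0$. In an analytic collar of $Y$ with coordinates $(y,t)$, write $\mu=\rho\,|dy\,dt|$ and $f^*|dx|=\rho'\,|dy\,dt|$. Near the sphere, define $\psi(y,t)=(y,\tau)$ by
$$\int_0^\tau\rho'(y,u)\,du=\int_0^t\rho(y,u)\,du.$$
Then $f\circ\psi$ is analytic and volume preserving, and its derivative is still homotopic to the framing. So near the sphere the framed structure is pulled back from $\mathbb R^q$, and the given map is null-homotopic. $\square$

### 3.2 A model for the orthogonal groups

Cartesian products and coordinate permutations make
$$\mathbf B=\coprod_qB\Gamma_q\longrightarrow\mathbf O=\coprod_qBO_q$$
a map of $E_\infty$-spaces, graded by the rank $q$. Let $\mathbb E(X)=\coprod_n(X^n)_{h\Sigma_n}$ be the free $E_\infty$-space on $X$. The rank two part of $\mathbb E(BO_1)$ is $BW_2$, and $W_2\subset D$. We form the pushouts of $E_\infty$-spaces
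$$\mathbf N=\mathbb E(BO_2)\otimes_{\mathbb E(BW_2)}\mathbb E(BO_1),\qquad\mathbf N^\delta=\mathbb E(BD)\otimes_{\mathbb E(BW_2)}\mathbb E(BO_1),$$
with rank $q$ parts $N_q$ and $N_q^\delta$. There are evident maps $\mathbf N^\delta\to\mathbf N\to\mathbf O$. Taking germs of linear maps at the origin lifts their composite to an $E_\infty$-map $\mathbf N^\delta\to\mathbf B$.

Put $m=\lfloor q/2\rfloor$, and let $G_q=(O_2\wr\Sigma_m)\times O_{q-2m}$ be the normalizer of a maximal torus of $O_q$. The map $BG_q\to BO_q$ factors through $N_q$. Its fibre $O_q/G_q$ is rationally acyclic, and in particular has Euler characteristic $1$.

**Lemma 3.2.1.** *The fibres of $N_q^\delta\to N_q$ are mod $p$ acyclic, and the fibres of $N_q\to BO_q$ are rationally acyclic.*

*Proof.* A map has acyclic fibres over a field if and only if it is a homology isomorphism for all local systems of vector spaces over that field. This follows from the Serre spectral sequence over the universal cover of the target.

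The space $N_q$ is the realization of a bar construction. Its terms are disjoint unions of spaces $B(O_2\wr\Sigma_a)\times BH'$, where $H'\subset O_{q-2a}$ is a product of groups $W_2\wr\Sigma_b$ and $W_c$. For $N_q^\delta$, the group $O_2$ is replaced by $D$. On each term the map has fibre $B\mathbb Q^a$, which gives the first claim.

For the second, it suffices to show that $BG_q\to N_q$ is a homology isomorphism with coefficients in $\mathbb Q$ and in the orientation character. We have
$$H_*(\mathbf N)=\mathbb Q[\beta_0,\beta_1,\dots]\otimes_{\mathbb Q[\beta_0]}\mathbb Q[\sigma]=\mathbb Q[\sigma,\beta_1,\beta_2,\dots],$$
where $\beta_j$ generates $H_{4j}(BO_2)$, $\sigma$ generates $H_0(BO_1)$, and $\beta_0=\sigma^2$. The rank $q$ part is $\sigma^{q-2m}\,\mathrm{Sym}^mH_*(BO_2)=H_*(BG_q)$.

With twisted coefficients, every term with $2a<q$ has zero homology, because $H'$ is finite and contains a reflection. If $q$ is odd, both sides therefore vanish. If $q$ is even, the remaining terms form the constant simplicial space $BG_q$. $\square$

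### 3.3 The spaces $B'_q$

Let $L$ be Bousfield localization with respect to $H_*(-;\bigoplus_p\mathbb F_p)$ [Bo]. It preserves finite products, and on simply connected spaces it is the product of the $p$-completions. Put $\mathbf P=\mathbf B\times_{\mathbf O}\mathbf N$, and let $L\mathbf P\to\mathbf N$ be its fibrewise localization. This is again a map of $E_\infty$-spaces.

By Lemma 3.2.1, the fibrewise localization of $\mathbf N^\delta$ is $\mathbf N$. Hence $\mathbf N^\delta\to\mathbf P$ induces an $E_\infty$-section $\mathbf N\to L\mathbf P$. We define
$$\mathbf B'=\coprod_qB'_q=\mathbf P\times_{L\mathbf P}\mathbf N.$$
By construction, $\mathbf N^\delta\to\mathbf P$ lifts to an $E_\infty$-map $\mathbf N^\delta\to\mathbf B'$. We write $\sigma\in B'_1$ for the image of the base point, and also for the map $B'_q\to B'_{q+1}$ given by multiplication with it.

**Lemma 3.3.1.** *For $q\ge3$, the fibres of $B'_q\to N_q$ are $(q-2)$-connected rational spaces.*

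*Proof.* They are fibres of $F_q\to LF_q$. Their $i$-th homotopy groups are therefore extensions of $\mathrm{Hom}(\mathbb Q,\pi_iF_q)$ by $\mathrm{Ext}(\mathbb Q,\pi_{i+1}F_q)$. Now use Lemma 3.1.1. $\square$

**Lemma 3.3.2.** *For every admissible group $\Pi$ on $\mathbb R^q$, the map $B\Pi\to B\Gamma_q$ lifts to $B'_q$. The lift of $B\Pi_j$, restricted to $B\Pi_{j-1}$, is homotopic to $\sigma^2$ times the lift of $B\Pi_{j-1}$.*

*Proof.* The map $BH\to BO_q$ factors through $N_q$, so Section 2.1 provides a map $B\Pi\to P_q$. Its restriction to $BH^\delta$ factors through $N_q^\delta$, and thus has a preferred lift to $B'_q$.

Both $BH^\delta$ and $B\Pi$ have mod $p$ acyclic fibres over $BH$. Hence $BH^\delta\to B\Pi$ is a fibrewise $L$-equivalence over $N_q$. On the other hand, $B'_q\to P_q$ is a base change of a map between fibrewise local spaces. So the preferred lift extends to $B\Pi$, uniquely up to contractible choice. All data used are compatible with adding trivial real coordinates, so the last claim follows from uniqueness. $\square$

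### 3.4 The obstruction class

For a map $Y\to X$, let $\mathcal E(Y)$ be the local system of spectra on $X$ whose value at $x$ is the cofibre of $\Sigma^\infty_+Y_x\to\mathbb S$. The map $\mathbb S\to\mathcal E(Y)$ defines a class $o(Y)\in H^0(X;\mathcal E(Y))$, which vanishes if there is a section. Conversely, if the fibres are $c$-connected, $X$ is a CW complex of dimension at most $2c+1$, and $o(Y)=0$, then there is a section [KW, Section 3].

**Proposition 3.4.1.** *For $q\ge3$ there are a local system $\mathcal E'$ of rational spectra on $BO_q$ and a class $o'\in H^0(BO_q;\mathcal E')$ such that:*

*(a) the pullback of $o'$ to $B'_q$ is zero;*

*(b) if $\dim X\le2q-1$ and $\nu:X\to BO_q$ satisfies $\nu^*o'=0$, then $\nu$ lifts to $B\Gamma_q$.*

*Proof.* Let $\mathcal E=\mathcal E(B\Gamma_q)$, and let $\mathcal E'=\mathrm{Hom}(\mathbb S_{\mathbb Q},\mathcal E)$ be the fibrewise function spectrum. The system $\mathcal E(B'_q)$ on $N_q$ is rational by Lemma 3.3.1. Hence its map to $\mathcal E|_{N_q}$ factors through $\mathcal E'|_{N_q}$. Let $o'$ be the image of $o(B'_q)$ in $H^0(N_q;\mathcal E')$. This group equals $H^0(BO_q;\mathcal E')$ by Lemma 3.2.1. Property (a) holds because a fibration pulled back to its own total space has a section.

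The image of $o'$ in $H^0(BO_q;\mathcal E)$ agrees with $o(B\Gamma_q)$ over $N_q$, and hence over $BG_q$. The Becker–Gottlieb transfer [BG] gives maps of local systems $\mathbb S\to\Sigma^\infty_+(O_q/G_q)\to\mathbb S$ whose composite has degree $\chi(O_q/G_q)=1$. So restriction to $BG_q$ is injective for any coefficients, and $o'$ maps to $o(B\Gamma_q)$. Property (b) now follows from Lemma 3.1.1. $\square$

## 4 Construction of lifts

In this section we solve the rational problem and prove Theorem 1.1. We use commutative algebras and modules in the derived category of $\mathbb Q$ [L]. Tensor products over algebras are derived.

### 4.1 Modules over an exterior algebra

Let $K=\prod_{j\ge1}K(\mathbb Q,4j)$. The Pontryagin character is an $E_\infty$-map $\mathbf O\to K$, and it identifies $H_*(K)$ with $\mathcal H$. The algebra $\Lambda=C_*(\Omega K)$ is equivalent to the exterior algebra on generators of degrees $3,7,11,\dots$, with zero differential. Local systems of rational spectra on $K$ are the same as $\Lambda$-modules.

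For a $\Lambda$-module $M$ put $\overline M=\mathbb Q\otimes_\Lambda M$. If $M$ is bounded below, then $M$ and $\overline M$ have the same lowest non-zero homology group.

For a space $X$ over $K$, let $M(X)$ be the $\Lambda$-module of chains on the fibre of $X\to K$. Then $\overline{M(X)}=C_*(X)$ and $M(K)=\mathbb Q$. A CW structure on $X$ gives a cell structure on $M(X)$, with one cell $\Lambda[i]$ for each $i$-cell. For a local system $\mathcal F$ of rational spectra on $K$ we have
$$H^0(X;\mathcal F)=[M(X),\mathcal F]_\Lambda.\tag{4.1.1}$$

The modules $R_q=M(B'_q)$ form a commutative $\Lambda$-algebra $R$, graded by rank, with a class $\sigma\in H_0(R_1)$. The map $\mathbf B'\to\mathbb N\times K$ induces an augmentation $R\to\mathbb Q[\sigma]$, and hence a ring homomorphism $H_*(\overline R)\to\mathcal H[\sigma]$. By Lemmas 3.2.1 and 3.3.1, the colimit of $H_*(B'_q)$ along $\sigma$ is $\mathcal H$. Consequently,
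$$\operatorname{colim}_qR_q\simeq\mathbb Q.\tag{4.1.2}$$

### 4.2 An algebra with bounded torsion

We have no control over the kernel of $H_*(\overline R)\to\mathcal H[\sigma]$. We therefore replace $R$ by a smaller algebra.

**Proposition 4.2.1.** *For every $k\ge1$ there are a connective commutative $\Lambda[\sigma]$-algebra $A$, graded by rank, a map $A\to R$, and an integer $\ell$, such that the induced homomorphism $\rho:H_*(\overline A)\to\mathcal H[\sigma]$ has the following properties:*

*(a) $H_i(\overline A_q)\to\mathcal H_i$ is surjective whenever $q\ge(1+\frac1k)\frac i2+2k^2$;*

*(b) $\sigma^\ell$ annihilates the kernel of $\rho$.*

*Proof.* We write $M\langle n\rangle$ for a module $M$ placed in rank $n$, and $\mathrm{Sym}$ for the free commutative $\Lambda$-algebra.

*Step 1: the Heisenberg groups.* Put $M_j=M(B\Pi_j)$. Lemma 3.3.2 gives maps $M_j\to R_{2j+2}$ that are compatible with $\sigma^2$. Since $BD$ is rationally acyclic, $M_0\simeq\Lambda$, and its map to $R_2$ is the class $\sigma^2$. Let $A^0=\Lambda[\sigma]$ and $\iota_0=\sigma^2:M_0\to A^0_2$. Inductively, put
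$$A^j=A^{j-1}\otimes_{\mathrm{Sym}(M_{j-1}\langle2j+2\rangle)}\mathrm{Sym}(M_j\langle2j+2\rangle),$$
using $\sigma^2\iota_{j-1}$ on the left, and let $\iota_j:M_j\to A^j_{2j+2}$ be the canonical map. The map to $R$ extends at every step. Let $A^\infty$ be the colimit.

By Lemma 2.2.1, $\overline M_j\simeq\overline M_{j-1}\oplus\mathbb Q[4j]$. Hence
$$\overline{A^j}\simeq\mathbb Q[\sigma,c_1,\dots,c_j],$$
where $c_j$ has degree $4j$ and rank $2j+2$, and maps to $\sigma^{2j+2}b_j$.

*Step 2: powers of the small generators.* Let $1\le j\le k$ and $n_j=2jk+2$. By Corollary 2.3.3 and Lemma 3.3.2, there are a finite complex $Z_j\to B'_{n_j}$ and a class $\zeta_j\in H_*(Z_j)$ that maps to $b_j^k$. Choose $l$ with $4l\ge\dim Z_j$ for all $j\le k$.

The cofibre of $\operatorname{colim}_qA^l_q\to\mathbb Q$ has no homology below degree $4l+4$, since this holds after applying $\mathbb Q\otimes_\Lambda-$. As $M(Z_j)$ has finitely many cells, all of dimension at most $4l$, the map $M(Z_j)\to\mathbb Q$ lifts to a map $g_j:M(Z_j)\to A^l_n$ for some large $n>n_k$.

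We now have two maps $M(Z_j)\to R_n$: the one induced by $g_j$, and $\sigma^{n-n_j}$ times the given one. They agree after composition with the augmentation. By (4.1.2) and finiteness, they are homotopic after increasing $n$. Choose such homotopies, and define
$$A=\Bigl(A^\infty\otimes_\Lambda\mathrm{Sym}\bigl(\textstyle\bigoplus_jM(Z_j)\langle n_j\rangle\bigr)\Bigr)\otimes_{\mathrm{Sym}(\bigoplus_jM(Z_j)\langle n\rangle)}\Lambda.$$
Here $M(Z_j)\langle n\rangle$ maps to the left factor by $\sigma^{n-n_j}-g_j$, and to $\Lambda$ by zero. The homotopies provide a map $A\to R$.

Let $(z_\alpha)$ be the union of homogeneous bases of the $H_*(Z_j)$; this is a finite set. Then $\overline A$ is represented by the free graded commutative algebra on $\sigma$, the $c_j$, the $z_\alpha$ and further generators $w_\alpha$. The only non-zero differentials of generators are
$$dw_\alpha=\sigma^{e_\alpha}z_\alpha-f_\alpha(\sigma,c_1,\dots,c_l),\qquad0<e_\alpha\le n,\tag{4.2.1}$$
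for certain polynomials $f_\alpha$. If $z_\alpha$ has odd degree, then $f_\alpha=0$.

*Step 3: proof of (a).* Consider a monomial $\prod b_j^{a_j}$ of degree $i=4\sum ja_j$. For $j>k$, represent $b_j^{a_j}$ by $c_j^{a_j}$, which has rank at most $2ja_j(1+\frac1k)$. For $j\le k$, write $a_j=ks+t$ with $0\le t<k$, and use $\zeta_j^sc_j^t$. Its rank is
$$2ja_j+2s+2t\le2ja_j(1+\tfrac1k)+2k.$$
The product of these classes has rank at most $(1+\frac1k)\frac i2+2k^2$. Multiplying by a power of $\sigma$ gives (a).

*Step 4: proof of (b).* By (4.2.1), $\overline{A^\infty}\to\overline A$ is an equivalence after inverting $\sigma$. So $\rho[\sigma^{-1}]$ is an isomorphism, and $\ker\rho$ is the $\sigma$-power torsion of $H_*(\overline A)$.

Let $C$ be the subalgebra generated by $\sigma,c_1,\dots,c_l$ and those pairs $z_\alpha,w_\alpha$ for which $z_\alpha$ is even. It is a finite Koszul complex over the Noetherian ring $\mathbb Q[\sigma,c_1,\dots,c_l,z_\alpha\text{ even}]$. Hence $H_*(C)$ is a finitely generated module, and its $\sigma$-power torsion is annihilated by a single power of $\sigma$. The same power works for $C[c_{l+1},c_{l+2},\dots]$.

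To obtain $\overline A$, we tensor this complex over $\mathbb Q[\sigma]$ with the finitely many algebras generated by $\sigma$ and a pair $z_\alpha,w_\alpha$ with $z_\alpha$ odd. In such an algebra, $d(w_\alpha^r)=r\sigma^{e_\alpha}z_\alpha w_\alpha^{r-1}$. So it is the direct sum of $\mathbb Q[\sigma]$ and of shifted cones of $\sigma^{e_\alpha}$. It follows that $\overline A$ is the direct sum of $C[c_{l+1},\dots]$ and a complex on which $\sigma^n$ is null-homotopic. This proves (b). $\square$

### 4.3 From homology to lifts

**Proposition 4.3.1.** *Let $k$ and $\ell$ be as in Proposition 4.2.1, and let $X$ be a CW complex over $K$ of dimension at most $d$, where $d\geq 1$. If*
$$q\ge(1+\tfrac1k)\tfrac d2+2k^2+1+\ell\lceil\sqrt d\,\rceil,$$
*then the map $M(X)\to\mathbb Q$ factors through $R_q=M(B'_q)$.*

*Proof.* Let $Q_q$ be the cofibre of $A_q\to\mathbb Q$. Multiplication by $\sigma$ gives maps $Q_q\to Q_{q+1}$ under $\mathbb Q$. It suffices to show that $M(X)\to Q_q$ is null.

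Put $q_1=\lceil(1+\frac1k)\frac d2\rceil+2k^2$. For $n\ge q_1$ and $i\le d$, property (a) and the long exact sequence embed $H_i(\overline Q_n)$ into $\ker\rho$. By (b),
$$\sigma^\ell:H_i(\overline Q_n)\to H_i(\overline Q_{n+\ell})\quad\text{is zero for }n\ge q_1,\ i\le d.\tag{4.3.1}$$

Let $I$ be the augmentation ideal of the exterior algebra $\Lambda$. We claim that $M(X)\to Q_{q_1+s\ell}$ lifts to $I^s\otimes_\Lambda Q_{q_1+s\ell}$ for every $s\ge0$. This is trivial for $s=0$. Given a lift for $s$, the obstruction to lifting it to $I^{s+1}\otimes_\Lambda Q_{q_1+s\ell}$ is a map
$$M(X)\longrightarrow(I^s/I^{s+1})\otimes_{\mathbb Q}\overline Q_{q_1+s\ell}.$$
The algebra $\Lambda$ acts on the target through its augmentation. By adjunction, this map is the same as a graded linear map from $H_*(X)$ to $(I^s/I^{s+1})\otimes H_*(\overline Q_{q_1+s\ell})$. It involves only the groups $H_i(\overline Q_{q_1+s\ell})$ with $i\le d$, so by (4.3.1) it becomes zero after applying $\sigma^\ell$. This proves the claim.

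The ideal $I^s$ begins in degree $3+7+\dots+(4s-1)=s(2s+1)$. For $s=\lceil\sqrt d\,\rceil$, the module $I^s\otimes_\Lambda Q_{q_1+s\ell}$ therefore has no homology in degrees at most $d$. Every map from $M(X)$ to it is null. $\square$

### 4.4 Proof of the main results

*Proof of Theorem 1.1.* We may assume $\varepsilon<1$. Choose $k$ with $(1+\frac1k)(2-\varepsilon)<2$. Let $q'=2m+1$ be the largest odd integer with $q'\le q$. For large $q$ we have $\dim X\le2q-1$, and Proposition 4.3.1 shows that
$$M(X)\to\mathbb Q\quad\text{factors through }M(B'_{q'}).\tag{4.4.1}$$
Here $X$ maps to $K$ by the Pontryagin character of $\nu$. By Proposition 3.4.1 (b), it remains to prove that $\nu^*o'=0$.

If $q$ is odd, let $Y\to X$ be the orientation cover of $\nu$. If $q$ is even, let $Y$ be the sphere bundle of $\nu$ over that cover. In both cases $Y\to BO_q$ factors through $BSO_{q'}$. Moreover, pullback to $Y$ is injective on cohomology with coefficients in any local system of rational spectra. For the double cover, this follows from the transfer. For the sphere bundle, the vanishing of the rational Euler class means that the map from its fibrewise chains to the constant system $\mathbb Q$ has a section.

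The composite $BSO_{q'}\to K\to\prod_{j\le m}K(\mathbb Q,4j)$ is a rational equivalence of simply connected spaces. It therefore induces an equivalence of the categories of local systems of rational spectra. Hence the restriction of the pair $(\mathcal E',o')$ to $BSO_{q'}$ is pulled back from a pair $(\mathcal F,o'')$ on $K$.

The map $B'_{q'}\to BO_q$ factors through $B'_q$. By Proposition 3.4.1 (a), $o''$ thus vanishes on the orientation cover of $B'_{q'}$. By the transfer, it vanishes on $B'_{q'}$. Now (4.1.1) and (4.4.1) show that $o''$ vanishes on $X$, and hence on $Y$. Since the Pontryagin character is stable, the pullbacks of $o''$ and $o'$ to $Y$ are identified. By injectivity, $\nu^*o'=0$. $\square$

*Proof of Corollary 1.2.* Let $M$ be the manifold. We have $n\le(2-\varepsilon')q$ for some $\varepsilon'>0$ depending only on $\varepsilon$. For large $n$, Theorem 1.1 provides a $\Gamma_q$-structure on $M$ with normal bundle $TM/\xi$. Apply Haefliger's theorem, as stated in Section 3.1, to the projection $TM\to TM/\xi$. $\square$
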